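\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Vol}{Vol}

\title{The order type of the critical values of the Yamabe functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the set of energies at which a Yamabe flow can come to rest, that is, the critical values of the Yamabe functional on a conformal class. This set is finite in dimensions at most $24$, but it can be infinite in higher dimensions. Using a one-sided \L ojasiewicz--Simon inequality that follows from work of Brendle, we show that it is always well ordered, of order type at most $\omega^\omega$. More precisely, its part below the energy of $k$ round spheres has order type at most $\omega^k$. We then show that all of these bounds are sharp. In every dimension $n\geq 30$, each closed manifold of positive scalar curvature carries a smooth conformal class which attains them for all $k$ at once. On the sphere, such classes come arbitrarily close to the round one.
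\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g_0)$ be a closed connected Riemannian manifold, $n\geq 3$, and write $N=\frac{2n}{n-2}$. The volume-normalized Yamabe flow
\[
\frac{\partial g}{\partial t}=-(R_g-r_g)g,
\]
where $r_g$ is the mean of the scalar curvature $R_g$, decreases the Yamabe functional
\[
\cY(g)=\Vol(M,g)^{-2/N}\int_M R_g\,dV_g
\]
on the conformal class $[g_0]$. By work of Brendle \cite{B05,B07} and the positive mass theorem, it converges to a metric of constant scalar curvature. Carlotto, Chodosh and Rubinstein \cite{CCR} analyzed the flow near its limit. They bounded the rate of convergence by means of the \L ojasiewicz--Simon inequality \cite{Simon}, and showed that polynomial rates do occur. The same inequality shows that nearby critical points of $\cY$ have equal energy. This article concerns the corresponding global question: what can the set of all critical values look like?

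If the Yamabe constant is not positive, there is just one critical value. By Obata's theorem \cite{Obata}, the same is true for the round sphere $\SS^n$. In the positive case it is convenient to record critical values as volumes. We set
\[
\cV(g_0):=\left\{\frac{\Vol(M,g)}{\Vol(\SS^n)}: g\in[g_0],\ R_g=n(n-1)\right\}
=\left\{\Big(\frac{\cY(g)}{\cY(\SS^n)}\Big)^{n/2}: g\in[g_0],\ R_g \text{ constant}\right\}.
\]
Schoen \cite{Schoen} conjectured that, outside the round class, the metrics appearing here form a compact set. This would force $\cV(g_0)$ to be finite. Khuri, Marques and Schoen \cite{KMS} proved the conjecture for $n\leq 24$, given the positive mass theorem. For $n\geq 25$ it is false. Brendle \cite{B08} and Brendle--Marques \cite{BM} found smooth metrics for which $\cV$ accumulates at $1$, and Gong--Li \cite{GL} found smooth metrics for which $\cV$ is unbounded. Examples of finite regularity had been given earlier by Ambrosetti--Malchiodi \cite{AM} and Berti--Malchiodi \cite{BeM}.

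We show that what survives of finiteness in all dimensions is a well ordering, and we determine how long it can be. The answer matches the theorem of J\o rgensen and Thurston \cite{Thurston} that the volumes of hyperbolic three-manifolds form a well ordered set of type $\omega^\omega$. Here bubbles play the part of cusps.

\subsection{Main Results}
Our first statement is a general upper bound.

\begin{theo}\label{theo:upper}
Suppose that $[g_0]$ has positive Yamabe constant. Then $\cV(g_0)$ and its closure are well ordered subsets of $\RR$. For every integer $k\geq1$, the set $\cV(g_0)\cap(0,k)$ has order type at most $\omega^k$. In particular, $\cV(g_0)$ has order type at most $\omega^\omega$.
\end{theo}

The next theorem shows that none of these bounds can be lowered, even if one fixes the manifold.

\begin{theo}\label{theo:sharp}
Let $n\geq30$. Suppose that $g_0$ has positive Yamabe constant and is conformally flat near some point. Then every $C^\infty$-neighborhood of $g_0$ contains a smooth metric $g$ such that $\cV(g)\cap(0,k)$ has order type exactly $\omega^k$ for every $k\geq 1$. Hence $\cV(g)$ has order type $\omega^\omega$.
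\end{theo}

\begin{coro}\label{coro:all}
Every closed manifold of dimension $n\geq30$ that admits a metric of positive scalar curvature admits a conformal class whose set of critical values has order type $\omega^\omega$. On $\SS^n$ there are such classes arbitrarily $C^\infty$-close to the round class.
\end{coro}

For the flow we obtain the following consequences. In contrast with the local theory, the second one does not require the flow to be near any particular critical point.

\begin{coro}\label{coro:flow}
Suppose that $[g_0]$ has positive Yamabe constant and is not the round class. Consider Yamabe flows of unit volume in $[g_0]$.
\begin{enumerate}
\item There is no infinite sequence of critical points in which each term is joined to the next by a non-stationary flow defined for all $t\in\RR$.
\item For every $c>0$ there are $\delta,C>0$ and $\beta>1$ such that every flow with $r_{g(0)}<c+\delta$ satisfies $r_{g(t)}-c\leq C(1+t)^{-\beta}$ for all $t\geq0$.
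\end{enumerate}
\end{coro}

We should be clear about the scope of these results. The hard analysis behind Theorem \ref{theo:upper} and Corollary \ref{coro:flow} is an estimate of Brendle, recalled as Theorem \ref{theo:brendle}, which rests on the positive mass theorem. Given that estimate, our deduction is short. Most of the new work is in Theorem \ref{theo:sharp}. Also, our results do not determine the largest possible order type when $25\leq n\leq 29$.

\subsection{Outline of proof of Theorem \ref{theo:sharp}}
We need a single smooth metric with the following property: to each solution in a large family one can add a further bubble, of arbitrarily small size, and obtain a new solution. As in \cite{B08,BM}, each bubble is held in place by a polynomial perturbation of the metric built from a Weyl tensor. The form of this perturbation, and the reduced energy $F$ of one bubble, are taken from those papers. The new difficulty is that a bubble of size $\lambda$ interacts with the solution already present at order $\lambda^{(n-2)/2}$, while a polynomial of degree $D$ acts on it at order $\lambda^{2D}$. Moreover, the sizes of the different bubbles must be allowed to be completely unrelated.

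\noindent{\it Step 1.} We find a polynomial of degree $6$ for which $F$ has a strict local minimum in every dimension $n\geq30$ (Proposition \ref{prop:F}). The polynomial of \cite{BM} has degree $8$, and would only be usable here when $n\geq35$.

\noindent{\it Step 2.} We place rescaled copies of this polynomial in infinitely many disjoint balls. For each finite set of balls we carry out a Lyapunov--Schmidt reduction (Lemma \ref{lemm:LS}).

\noindent{\it Step 3.} In Proposition \ref{prop:add} we compute the change in the reduced energy when one bubble is added. The error is small compared with the contribution of that bubble alone, however large the others are.

\noindent{\it Step 4.} This lets us minimize the reduced energy in all bubbles at once. Letting the bubbles shrink one at a time then produces accumulation points of every finite order.

\subsection{Structure of the article}
Section \ref{sec:prelim} fixes notation and states the results we quote. Section \ref{sec:loj} contains the proofs of Theorem \ref{theo:upper} and Corollary \ref{coro:flow}. Theorem \ref{theo:sharp} and Corollary \ref{coro:all} are proved in Section \ref{sec:constr}. The computation of $F$ is in Appendix \ref{app:F}, and the estimates for a single bubble are in Appendix \ref{app:one}.

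\section{Definitions and Preliminaries}\label{sec:prelim}

We write
\[
p=N-1,\qquad N'=\frac{2n}{n+2},\qquad c_n=\frac{n-2}{4(n-1)},\qquad \kappa=n(n-2),\qquad L_g=-\Delta_g+c_nR_g.
\]
For $u\in H^1(M)$ let
\[
J_g(u)=\int_M\big(|\nabla u|_g^2+c_nR_gu^2-(n-2)^2u_+^N\big)\,dV_g,
\qquad\text{so that}\qquad J_g'(u)=2(L_gu-\kappa u_+^p).
\]
If the Yamabe constant is positive, then $L_g$ is coercive, and every nonzero critical point of $J_g$ is smooth \cite{Tru} and positive. The metric $u^{N-2}g$ then has scalar curvature $4n(n-1)$, and $J_g(u)=2(n-2)\int_M u^N\,dV_g$.

On $\RR^n$ the functions
\[
U_a(x)=\Big(\frac{\epsilon}{\epsilon^2+|x-\xi|^2}\Big)^{\frac{n-2}2},\qquad a=(\xi,\epsilon)\in\RR^n\times(0,\infty),
\]
solve $-\Delta U_a=\kappa U_a^p$. Denoting their common energy by $J_0$, we have
\begin{equation}\label{eq:V}
\cV(g)=\{J_g(u)/J_0: u\neq0,\ J'_g(u)=0\}.
\end{equation}
Let $Z_{a,0},\dots,Z_{a,n}$ be the derivatives of $U_a$ with respect to $a$. They span the kernel of the form
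\[
Q_a(\phi,\psi)=\int_{\RR^n}\big(\nabla\phi\cdot\nabla\psi-\kappa pU_a^{p-1}\phi\psi\big)
\]
on $\dot H^1(\RR^n)$; see \cite{BE}. The potential term is compact, so $Q_a$ defines an invertible operator on
\[
\cE_a=\Big\{\psi\in\dot H^1(\RR^n):\int_{\RR^n}\psi\,U_a^{p-1}Z_{a,l}=0\text{ for } 0\leq l\leq n\Big\}.
\]

We use three known results about sequences of conformal metrics. In each, $[g_0]$ has positive Yamabe constant. The first is a consequence of Struwe's decomposition \cite{Struwe}; see \cite[Chapter 3]{DHR} for closed manifolds.

\begin{theo}\label{theo:struwe}
Let $u_\nu$ be nonzero critical points of $J_{g_0}$ with $J_{g_0}(u_\nu)/J_0\to v<\infty$. Then either a subsequence converges smoothly to a positive critical point, or $v=v_0+k$ for some $v_0\in\cV(g_0)\cup\{0\}$ and some integer $k\geq1$.
\end{theo}

The second follows at once from the \L ojasiewicz--Simon inequality \cite{Simon}, \cite[\S3]{CCR}.

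\begin{theo}\label{theo:simon}
If critical points $u_\nu$ of $J_{g_0}$ converge smoothly to a positive critical point $u$, then $J_{g_0}(u_\nu)=J_{g_0}(u)$ for all large $\nu$.
\end{theo}

The third is the main estimate in Brendle's proof that the flow converges.

\begin{theo}[\cite{B05,B07}]\label{theo:brendle}
Suppose that $[g_0]$ is not the round class. Let $c>0$, and let $g_\nu\in[g_0]$ be metrics of unit volume with $\|R_{g_\nu}-c\|_{L^{N'}(g_\nu)}\to0$. Then there are $\gamma\in(0,1)$ and $C>0$ such that, along a subsequence,
\[
r_{g_\nu}-c\leq C\|R_{g_\nu}-c\|_{L^{N'}(g_\nu)}^{1+\gamma}.
\]
\end{theo}

For $3\leq n\leq5$ this is \cite[Proposition 3.3]{B05}. It is phrased there for time slices of a flow, but its proof in \cite[\S\S4--7]{B05} uses only the two hypotheses on $g_\nu$ that we have stated. The extension to $n\geq6$ is carried out in \cite{B07}. It requires the conformal blow-up of $M$ to have positive mass at each point where the Weyl tensor vanishes to high order. This is supplied by the positive mass theorem in all dimensions \cite{SY}.

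Finally, we recall some facts about ordinals. For a closed set $A\subset\RR$, let $A^{(0)}=A$ and let $A^{(k+1)}$ be the set of accumulation points of $A^{(k)}$. If $A$ is well ordered, its increasing enumeration $\alpha\mapsto a_\alpha$ is a homeomorphism from an ordinal onto $A$. Thus, for $k\geq1$, the least element of $A^{(k)}$ is $a_{\omega^k}$, and $A^{(k)}$ is empty if there is no element with this index. The points $a_{\alpha+1}$ are isolated in $A$.

\section{A one-sided \L ojasiewicz--Simon inequality and the order type}\label{sec:loj}

We first put Theorem \ref{theo:brendle} in a uniform form. The resulting inequality holds on a whole band of energies, but only above the given level.

\begin{prop}\label{prop:onesided}
Suppose that $[g_0]$ has positive Yamabe constant and is not the round class. For every $c>0$ there are $\delta>0$ and $\theta\in(0,\frac12)$ such that
\[
(r_g-c)^{1-\theta}\leq \|R_g-r_g\|_{L^{N'}(g)}
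\]
for all $g\in[g_0]$ of unit volume with $c<r_g<c+\delta$.
\end{prop}

\begin{proof}
If not, then for each $\nu\geq3$ there is a metric $g_\nu$ of unit volume such that $y_\nu:=r_{g_\nu}-c$ lies in $(0,1/\nu)$ and $\|R_{g_\nu}-r_{g_\nu}\|_{L^{N'}}<y_\nu^{1-1/\nu}$. Hence $\|R_{g_\nu}-c\|_{L^{N'}}\leq2y_\nu^{1-1/\nu}\to0$. Theorem \ref{theo:brendle} gives $y_\nu\leq Cy_\nu^{(1-1/\nu)(1+\gamma)}$ along a subsequence. The exponent tends to $1+\gamma$ and $y_\nu\to0$, so this is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:upper}]
We may assume that $[g_0]$ is not round. Let $A$ be the closure of $\cV=\cV(g_0)$. Its least element is positive because the Yamabe constant is. By Proposition \ref{prop:onesided}, for each $v>0$ some interval $(v,v+\delta)$ is disjoint from $\cV$, and therefore from $A$. So $A$ contains no strictly decreasing sequence, which means that it is well ordered.

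Let $v\in A^{(1)}$, so that $v$ is a limit of distinct elements of $\cV$. By Theorem \ref{theo:simon}, the corresponding critical points have no smoothly convergent subsequence. Theorem \ref{theo:struwe} thus yields
\[
A^{(1)}\subset\bigcup_{i\geq1}\big((A\cup\{0\})+i\big)\subset[1,\infty).
\]
The union is locally finite. Taking accumulation points repeatedly, we get $A^{(k+1)}\subset\bigcup_{i\geq1}(A^{(k)}+i)$ for $k\geq1$. By induction,
\begin{equation}\label{eq:rank}
A^{(k)}\subset[k,\infty)\qquad\text{for all }k\geq1.
\end{equation}
Hence $a_{\omega^k}\geq k$ whenever this element exists. So $A\cap(0,k)$ has order type at most $\omega^k$, and the same holds for its subset $\cV\cap(0,k)$. Letting $k\to\infty$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:flow}]
Along a flow of unit volume, $y=r_{g(t)}-c$ satisfies $y'=-\frac{n-2}2\|R_g-r_g\|_{L^2(g)}^2$. The energies in a sequence as in (1) would therefore decrease strictly, which contradicts Theorem \ref{theo:upper}.

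For (2), take $\delta$ and $\theta$ from Proposition \ref{prop:onesided}. Since $N'<2$, we have $y'\leq-\frac{n-2}{2}y^{2-2\theta}$ as long as $y>0$. Integrating gives the claim with $\beta=1/(1-2\theta)$.
\end{proof}

\section{Conformal classes of type $\omega^\omega$}\label{sec:constr}

Throughout this section $n\geq30$. In particular $1<p<2$.

\subsection{The model perturbation}
For $i,k\in\{1,\dots,n\}$ let $w_{ik}=1$ if $i-k\equiv\pm1 \pmod n$, let $w_{ik}=-1$ if $i-k\equiv\pm2 \pmod n$, and let $w_{ik}=0$ otherwise. Define a symmetric tensor on $\RR^n$ by
\[
H(x)=\sum_{i<k}w_{ik}\,(x_ie_k-x_ke_i)\otimes(x_ie_k-x_ke_i).
\]
Clearly $H\neq0$ and $H(x)x=0$. Since $\sum_kw_{ik}=0$ for each $i$, the tensor $H$ is trace-free and divergence-free, and its entries are harmonic. Multiplying $H$ by a radial function keeps it trace-free and divergence-free. For a real number $\tau$, to be chosen, we set
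\[
\bar H(x)=f(|x|^2)H(x),\qquad f(s)=\tau-20s+3s^2.
\]

Repeated indices are summed from now on. Let $q_a=\bar H_{ik}\partial_i\partial_kU_a$, which belongs to $L^{N'}(\RR^n)$. Let $z_a\in\cE_a$ be the solution of $Q_a(z_a,\psi)=-\int q_a\psi$ for all $\psi\in\cE_a$. Equivalently, for suitable constants $\beta_l$,
\begin{equation}\label{eq:z}
-\Delta z_a-\kappa pU_a^{p-1}z_a=-q_a+\sum_l\beta_lU_a^{p-1}Z_{a,l}.
\end{equation}
Both $z_a\in\dot H^1$ and the $\beta_l$ depend continuously on $a$. Following \cite{B08}, we define
\begin{equation}\label{eq:F}
F(a)=F_0(a)+\int_{\RR^n}q_az_a,\qquad
F_0(a)=\frac12\int_{\RR^n}|\bar H\nabla U_a|^2-\frac{c_n}4\int_{\RR^n}|\partial\bar H|^2U_a^2.
\end{equation}
The next result is proved in Appendix \ref{app:F}.

\begin{prop}\label{prop:F}
For each $n\geq30$ there is $\tau$ such that $F$ has a strict local minimum at $a_*=(0,1)$, and $F(a_*)<0$.
\end{prop}

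We fix this $\tau$. We also fix a small closed ball $K$ centered at $a_*$ and a number $\delta_0>0$ such that
\begin{equation}\label{eq:K}
\min_KF=F(a_*)<-\delta_0,\qquad \min_{\partial K}F>F(a_*)+2\delta_0.
\end{equation}

\subsection{The metrics}
Let $g_0$ be as in Theorem \ref{theo:sharp}. After a conformal change we may assume that $(M,g_0)$ contains the Euclidean unit ball. In it, choose pairwise disjoint balls $B_{3\rho_j}(x_j)\subset B_{1/2}(0)$, $j\geq1$. Let $\chi$ be a smooth radial cutoff with $0\leq\chi\leq1$, equal to $1$ on $B_1$ and supported in $B_2$. Put $\chi_j(x)=\chi((x-x_j)/\rho_j)$. For $\mu_j>0$ and $\lambda_j\in(0,1]$ define
\[
h_j(x)=\sigma_j\,\chi_j(x)\,\bar H\Big(\frac{x-x_j}{\lambda_j}\Big),\qquad\sigma_j=\mu_j\lambda_j^6.
\]
Let $g=\exp(\sum_jh_j)$ on the unit ball and $g=g_0$ elsewhere. Since each $h_j$ is trace-free, $dV_g=dV_{g_0}$.

The polynomial $\lambda^6\bar H(x/\lambda)$ has coefficients bounded independently of $\lambda\in(0,1]$. So, given $m\geq2$ and $\varepsilon>0$, we can fix the $\mu_j$ once and for all so that $\|h_j\|_{C^{m+j}}\leq2^{-j}\varepsilon$ for every choice of $\lambda_j$. Denote by $\cG$ the family of metrics obtained from all sequences $(\lambda_j)$. This family is bounded in every $C^i$ norm. For large $m$ and small $\varepsilon$ it lies in the given neighborhood of $g_0$, and $L_g$ is uniformly coercive on it. It remains to choose the $\lambda_j$.

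We abbreviate $J=J_g$ and write $\|\cdot\|$ for the norm of $H^1(M,g_0)$ and of its dual. Since $p<2$, uniformly for $g\in\cG$ we have
\begin{equation}\label{eq:holder}
\|J''(u)-J''(v)\|\leq C\|u-v\|^{p-1}.
\end{equation}

\subsection{The Lyapunov--Schmidt reduction}
For a function $\phi$ on $\RR^n$ let
\[
T_j\phi(x)=\lambda_j^{-\frac{n-2}2}\phi\Big(\frac{x-x_j}{\lambda_j}\Big),\qquad
S_j\phi(x)=\lambda_j^{-\frac{n+2}2}\phi\Big(\frac{x-x_j}{\lambda_j}\Big).
\]
These are isometries of $\dot H^1(\RR^n)$ and of $L^{N'}(\RR^n)$ respectively. For a finite set $I$ of indices and $\mathbf a=(a_i)\in K^I$, put
\[
U_i=\chi_iT_iU_{a_i},\qquad W_{\mathbf a}=\sum_{i\in I}U_i,\qquad Y_{i,l}=\chi_iS_i(U_{a_i}^{p-1}Z_{a_i,l}),
\]
\[
E_{\mathbf a}=\Big\{w\in H^1(M):\int_M wY_{i,l}=0\text{ for }i\in I,\ 0\leq l\leq n\Big\}.
\]
The following lemma is of a standard kind. We include the proof because we need constants that do not depend on the relative sizes of the bubbles.

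\begin{lemm}\label{lemm:LS}
Fix $k\geq1$. There is $C>0$ such that, for every sufficiently small $\eta>0$, there is $t>0$ with the following property. Let $g\in\cG$ and $|I|\leq k$, and suppose that $\lambda_i\leq t\rho_i$ for all $i\in I$. Then:
\begin{enumerate}
\item For each $\mathbf a\in K^I$ there is $w_{\mathbf a}\in E_{\mathbf a}$ with $\|w_{\mathbf a}\|\leq\eta/2$ such that $J'(W_{\mathbf a}+w_{\mathbf a})$ vanishes on $E_{\mathbf a}$.
\item If $w\in E_{\mathbf a}$ and $\|w\|\leq\eta$, then $\|w-w_{\mathbf a}\|\leq C\|J'(W_{\mathbf a}+w)|_{E_{\mathbf a}}\|$.
\item The function $\Phi_I(\mathbf a)=J(W_{\mathbf a}+w_{\mathbf a})$ is $C^1$. If $I\neq\emptyset$ and $\mathbf a$ is an interior critical point of $\Phi_I$, then $W_{\mathbf a}+w_{\mathbf a}$ is a nonzero critical point of $J$.
\end{enumerate}
For $I=\emptyset$ we have $w_{\mathbf a}=0$ and $\Phi_I=0$.
\end{lemm}

\begin{proof}
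The family $\cG$ is bounded in $C^2$, and $g$ agrees with the Euclidean metric at $x_i$. So as $t\to0$, the metric rescaled by $\lambda_i^{-2}$ about $x_i$ converges to the Euclidean metric, while the rescaled cutoffs tend to $1$. The $U_i$ have disjoint supports. It follows that $\|J'(W_{\mathbf a})\|\to0$ uniformly as $t\to0$.

We claim that, for small $t$, the restriction $\Lambda$ of $J''(W_{\mathbf a})$ to $E_{\mathbf a}$ has an inverse of norm at most some $C_0=C_0(k)$. Since $\Lambda$ is symmetric, it suffices to bound it from below. If this fails, there is a sequence of data with $t\to0$, and there are $w\in E_{\mathbf a}$ with $\|w\|=1$ and $\Lambda w\to0$.

Follow one of the at most $k$ bubbles along this sequence. The functions $T_i^{-1}(\chi_iw)$ lie in $\cE_{a_i}$ and are bounded in $\dot H^1$. After passing to a subsequence, $a_i\to a$ and these functions converge weakly to some $w_\infty\in\cE_a$. Given $\psi\in C_c^\infty(\RR^n)$, we can choose bounded constants $d_l$ so that $\chi_iT_i(\psi-\sum_ld_lZ_{a_i,l})\in E_{\mathbf a}$. Testing $\Lambda w$ with this function, and using that the $Z_{a,l}$ lie in the kernel of $Q_a$, we get $Q_a(w_\infty,\psi)=0$. Hence $w_\infty=0$. By local compactness and H\"older's inequality, $\int U_i^{p-1}w^2\to0$. This holds for each bubble, so $\Lambda[w,w]=2\int wL_gw+o(1)$. This contradicts the coercivity of $L_g$, and the claim follows.

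By \eqref{eq:holder}, for small $\eta$ the map
\[
w\mapsto w-\Lambda^{-1}\big(J'(W_{\mathbf a}+w)|_{E_{\mathbf a}}\big)
\]
has Lipschitz constant at most $\frac12$ on the $\eta$-ball of $E_{\mathbf a}$. For small $t$ it preserves the $\eta/2$-ball. This gives (1), and (2) with $C=2C_0$.

By (1) we can write $J'(W_{\mathbf a}+w_{\mathbf a})=\sum_{i,l} d_{i,l}Y_{i,l}$. The implicit function theorem, applied to this equation together with the constraints, shows that $w_{\mathbf a}$ is $C^1$ in $\mathbf a$. Let $\partial$ denote the derivative with respect to a component of $a_i$. Differentiating the constraints, we obtain
\[
\partial\Phi_I=\sum_ld_{i,l}\Big(\int Y_{i,l}\,\partial U_i-\int w_{\mathbf a}\,\partial Y_{i,l}\Big).
\]
The functions $\partial Y_{i,l}$ are bounded in $L^{N'}$. So, for small $t$ and $\eta$, the matrix in parentheses is close to the invertible Gram matrix $\big(\int U_{a_i}^{p-1}Z_{a_i,l}Z_{a_i,l'}\big)$. At a critical point of $\Phi_I$ all the $d_{i,l}$ therefore vanish. Finally, $W_{\mathbf a}+w_{\mathbf a}\neq0$ because $\|W_{\mathbf a}\|$ is bounded below when $I\neq\emptyset$.
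\end{proof}

For each $k$ we fix $\eta=\eta_k$ and $t=t_k$ as in the lemma. We take $\eta_k$ small enough for the regularity estimate \eqref{eq:bounded} below.

\subsection{Adding one bubble}
The following estimate is the heart of the construction. The point is its uniformity in the other bubbles, whose own error terms may be far larger than $\sigma_j^2$.

\begin{prop}\label{prop:add}
Fix $j$ and $k$. Let $I\ni j$ with $|I|\leq k$, and suppose that $\lambda_i\leq t_k\rho_i$ for all $i\in I$. Let $\mathbf a\in K^I$, and let $\mathbf a'$ be its restriction to $I'=I\setminus\{j\}$. Then, as $\lambda_j\to0$,
\begin{equation}\label{eq:add}
\Phi_I(\mathbf a)=\Phi_{I'}(\mathbf a')+J_0+\sigma_j^2\big(F(a_j)+o(1)\big),
\end{equation}
uniformly in $I$, in $\mathbf a$, and in all the $\lambda_i$ with $i\neq j$.
\end{prop}

\begin{proof}
We write $\lambda,\sigma,a$ for $\lambda_j,\sigma_j,a_j$. Constants may depend on $j$ and $k$, so $\sigma$ is comparable to $\lambda^6$. Since $n\geq30$, we have $\lambda^{(n-2)/2}=o(\sigma^2)$.

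Let $u=W_{\mathbf a'}+w_{\mathbf a'}$. The functional $J'(u)$ is a combination of the $Y_{i,l}$ with $i\in I'$. It therefore vanishes on $E_{\mathbf a}$, and also on all functions supported in $B_{3\rho_j}(x_j)$. On that ball $u=w_{\mathbf a'}$ solves $L_gu=Vu$, where $V=\kappa u_+^{p-1}$ has $L^{n/2}$ norm at most $C\eta_k^{p-1}$. As $\eta_k$ is small, Moser iteration gives an interior $L^s$ bound for some $s>N$, and then
\begin{equation}\label{eq:bounded}
|u|\leq C\qquad\text{on }B_{2\rho_j}(x_j).
\end{equation}
Apart from the equation and the constraints, this bound is all that we will use about the other bubbles.

We first consider $v_0=u+U_j$. For $b\in\RR$ and $U\geq0$ we have the elementary inequalities
\begin{align*}
|(b+U)_+^N-b_+^N-U^N|&\leq C(|b|^pU+|b|U^p),\\
|(b+U)_+^p-b_+^p-U^p|&\leq C(|b|U)^{p/2}.
\end{align*}
By direct integration,
\[
\int(U_j+U_j^p)=O(\lambda^{\frac{n-2}2})=o(\sigma^2),\qquad
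\|U_j^{p/2}\|_{L^{N'}}=O(\lambda^{\frac{n+2}4}|\log\lambda|)=o(\sigma).
\]
Moreover, $\int U_jL_gu=\kappa\int U_ju_+^p=o(\sigma^2)$. Together with \eqref{eq:bounded}, these bounds give
\[
J(v_0)=J(u)+J(U_j)+o(\sigma^2),\qquad J'(v_0)=J'(u)+J'(U_j)+o(\sigma).
\]
Inserting Lemma \ref{lemm:one} from Appendix \ref{app:one}, we find
\begin{align}
J(v_0)&=J(u)+J_0+\sigma^2F_0(a)+o(\sigma^2),\label{eq:J0}\\
J'(v_0)&=J'(u)+2\sigma\chi_jS_jq_a+o(\sigma).\label{eq:J1}
\end{align}

Next we remove the term of order $\sigma$ from \eqref{eq:J1}. Let $\hat z=\chi_jT_jz_a$. The set $\{z_a:a\in K\}$ is compact in $\dot H^1$. So, uniformly in $a$, the functions $\hat z$ are bounded in $H^1$, tend to zero in $L^2$, and concentrate their gradient at $x_j$. In particular, $L_g\hat z=\chi_jS_j(-\Delta z_a)+o(1)$ in $H^{-1}$. By \eqref{eq:bounded} we also have $|(v_0)_+^{p-1}-U_j^{p-1}|\leq C$ on the support of $\hat z$. Equation \eqref{eq:z} now gives
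\begin{equation}\label{eq:J2}
J''(v_0)\hat z=-2\chi_jS_jq_a+2\sum_l\beta_lY_{j,l}+o(1).
\end{equation}

The function $w_{\mathbf a'}+\sigma\hat z$ satisfies the constraints defining $E_{\mathbf a}$ for all $i\neq j$. It nearly satisfies the remaining ones. Indeed, $\int w_{\mathbf a'}Y_{j,l}=O(\int U_j^p+\lambda^{(n+2)/2})=o(\sigma)$ by \eqref{eq:bounded}, and $\int\hat zY_{j,l}=o(1)$ because $z_a\in\cE_a$. Hence there is a combination $\zeta$ of the functions $\chi_jT_jZ_{a,l}$, with $\|\zeta\|=o(\sigma)$, such that
\[
v:=v_0+\sigma\hat z+\zeta\in W_{\mathbf a}+E_{\mathbf a}.
\]
By \eqref{eq:holder}, \eqref{eq:J1} and \eqref{eq:J2},
\[
J'(v)=J'(u)+2\sigma\sum_l\beta_lY_{j,l}+o(\sigma).
\]
The first two terms vanish on $E_{\mathbf a}$, and $\|v-W_{\mathbf a}\|\leq\eta_k$ for small $\lambda$. So Lemma \ref{lemm:LS}(2) shows that $v-(W_{\mathbf a}+w_{\mathbf a})$ has norm $o(\sigma)$. This difference lies in $E_{\mathbf a}$, on which $J'(W_{\mathbf a}+w_{\mathbf a})$ vanishes. Therefore
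\[
\Phi_I(\mathbf a)=J(v)+o(\sigma^2).
\]

It remains to expand $J(v)$ about $v_0$. Since $J'(u)$ annihilates $\hat z$ and $\zeta$, equations \eqref{eq:J1} and \eqref{eq:J2} yield
\[
J(v)=J(v_0)+2\sigma^2\int q_az_a-\sigma^2\int q_az_a+o(\sigma^2).
\]
Combined with \eqref{eq:J0} and \eqref{eq:F}, this is \eqref{eq:add}.
\end{proof}

\subsection{Construction of the solutions}

\begin{proof}[Proof of Theorem \ref{theo:sharp}]
For each $j$, choose $\lambda_j$ so small that $\sigma_j\leq1/j$ and, for every $k\leq j$, both $\lambda_j\leq t_k\rho_j$ and the term $o(1)$ in \eqref{eq:add} is at most $\delta_0$ in absolute value. By the uniformity in Proposition \ref{prop:add}, these choices do not interfere with one another. They determine a metric $g\in\cG$.

Fix $k\geq1$. For $I\subset\{k,k+1,\dots\}$ with $|I|\leq k$, let $m_I$ be the minimum of $\Phi_I$ on $K^I$. If some $a_j$ lies on $\partial K$, then replacing it by $a_*$ strictly decreases $\Phi_I$, by \eqref{eq:add} and \eqref{eq:K}. Thus the minimum is attained in the interior. By Lemma \ref{lemm:LS}(3) and \eqref{eq:V}, we have $m_I/J_0\in\cV(g)$ whenever $I\neq\emptyset$.

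Taking minima in \eqref{eq:add}, we obtain for $j\in I$
\begin{equation}\label{eq:increment}
\sigma_j^2\big(F(a_*)-\delta_0\big)\leq m_I-m_{I\setminus\{j\}}-J_0\leq\sigma_j^2\big(F(a_*)+\delta_0\big)<0.
\end{equation}
For $0\leq l\leq k$ define
\[
X_l=\{m_I/J_0+k-l:\ I\subset\{k,k+1,\dots\},\ |I|=l\}.
\]
Then $X_k\subset\cV(g)$ and $X_0=\{k\}$. Fix $I\setminus\{j\}$ in \eqref{eq:increment} and let $j\to\infty$. This shows that every point of $X_{l-1}$ is a limit of strictly smaller points of $X_l$. If $A$ is the closure of $\cV(g)$, it follows by induction that $X_{k-l}\subset A^{(l)}$. In particular, $k\in A^{(k)}$.

By Theorem \ref{theo:upper} the set $A$ is well ordered, and by \eqref{eq:rank} the point $k$ is the least element of $A^{(k)}$. So $k=a_{\omega^k}$. The points $a_{\alpha+1}$ with $\alpha<\omega^k$ are isolated in $A$, so they belong to $\cV(g)$, and they form a set of type $\omega^k$. Hence $\cV(g)\cap(0,k)$ has order type exactly $\omega^k$.
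\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:all}]
Take a metric of positive scalar curvature. In normal coordinates at a point, interpolate with a cutoff between it and the Euclidean metric on the annulus $s\leq|x|\leq2s$. As $s\to0$, the resulting metrics converge in $C^1$ and have uniformly bounded curvature. Their conformal Laplacians are therefore coercive for small $s$, and Theorem \ref{theo:sharp} applies. On $\SS^n$ the theorem applies directly to the round metric.
\end{proof}

In these examples there are critical points with energy just below each level $k^{2/n}\cY(\SS^n)$. So the restriction to $r_g>c$ in Proposition \ref{prop:onesided} cannot be removed.

\appendix

\section{Computing $F$}\label{app:F}

Here we prove Proposition \ref{prop:F}. Since $\bar H$ is trace-free and $\bar H(x)x=0$, we have
\begin{align*}
\bar H\nabla U_a&=(n-2)\,\epsilon^{\frac{n-2}2}(\epsilon^2+|x-\xi|^2)^{-\frac n2}\,\bar H\xi,\\
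q_a&=n(n-2)\,\epsilon^{\frac{n-2}2}(\epsilon^2+|x-\xi|^2)^{-\frac{n+2}2}\,\bar H_{ik}\xi_i\xi_k.
\end{align*}
Thus $F=F_0+O(|\xi|^4)$ near $a_*$, and $F(0,\epsilon)=-\frac{c_n}4\int|\partial\bar H|^2U_{(0,\epsilon)}^2<0$.

The function $F_0$ is smooth. Like $H$, it is invariant under sign changes and cyclic permutations of the coordinates. So at $\xi=0$ we have $\partial_\xi F_0=0$ and $\partial_\epsilon\partial_\xi F_0=0$, and the Hessian in $\xi$ is a multiple of the identity. It therefore suffices to find $\tau$ such that
\begin{equation}\label{eq:goal}
\partial_\epsilon F_0=0,\qquad\partial_\epsilon^2F_0>0,\qquad\Delta_\xi F_0>0\qquad\text{at }a_*.
\end{equation}

Write $(f_0,f_1,f_2)=(\tau,-20,3)$ and $\gamma=\int_{\SS^{n-1}}|H|^2$. The entries of $H$ are harmonic quadratics, so $\int_{\SS^{n-1}}|\partial H|^2=2(n+2)\gamma$. Also, with $f$ and $f'$ evaluated at $|x|^2$,
\[
|\partial\bar H|^2=f^2|\partial H|^2+\big(8ff'+4|x|^2(f')^2\big)|H|^2.
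\]
Hence
\[
\int_{\partial B_r}|\partial\bar H|^2=2\gamma\sum_{m=0}^4b_mr^{n+1+2m},\qquad b_m=\sum_{i+j=m}(n+2+2m+2ij)f_if_j.
\]
Explicitly,
\begin{gather*}
b_0=(n+2)\tau^2,\qquad b_1=-40(n+4)\tau,\qquad b_2=6(n+6)\tau+400(n+8),\\
b_3=-120(n+12),\qquad b_4=9(n+18).
\end{gather*}
Define
\[
M_m=\int_0^\infty\frac{r^{n+1+2m}\,dr}{(1+r^2)^{n-2}},\qquad N_m=\int_0^\infty\frac{r^{n+1+2m}\,dr}{(1+r^2)^{n}}.
\]
Integration by parts gives
\[
\frac{M_{m+1}}{M_m}=\frac{n+2+2m}{n-8-2m},\qquad\frac{N_{m+1}}{N_m}=\frac{n+2+2m}{n-4-2m}.
\]

We have $F_0(0,\epsilon)=-\frac{c_n\gamma}2\sum_mb_mM_m\epsilon^{2m+4}$. So the first two conditions in \eqref{eq:goal} amount to $P(\tau)=0$ and $P_2(\tau)<0$, where
\[
P(\tau)=\sum_m(m+2)b_mM_m,\qquad P_2(\tau)=\sum_mm(m+2)b_mM_m.
\]

For the third condition we use
\[
\Delta(1+r^2)^{2-n}=2(n-2)\frac{(n-2)r^2-n}{(1+r^2)^{n}},\qquad(n-2)N_{m+1}-nN_m=\frac{4(n-1)(m+1)}{n+2+2m}N_{m+1}.
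\]
The first term of $F_0$ contributes $(n-2)^2\gamma\sum_{i,j}f_if_jN_{i+j+1}$ to $\Delta_\xi F_0(a_*)$. The second contributes $-(n-2)^2\gamma\sum_m\frac{m+1}{n+2+2m}b_mN_{m+1}$. Adding them, we get $\Delta_\xi F_0(a_*)=-(n-2)^2\gamma N_2\,S(\tau)$, where
\[
S(\tau)=-40\tau+\frac{12(n+6)\tau+800(n+9)}{n-8}-\frac{120(n+6)(3n+40)}{(n-8)(n-10)}+\frac{36(n+6)(n+8)(n+20)}{(n-8)(n-10)(n-12)}.
\]

Now put $n=30+y$ with $y\geq0$, and let $\Pi=(n-8)(n-10)(n-12)(n-14)$. Expanding at $\tau=30$, we find
\begin{align*}
\frac{\Pi\,P(30)}{(n+2)M_0}&=-(26y^4+3896y^3+50488y^2+817504y+723456),\\
\frac{\Pi\,P_2(30)}{(n+2)M_0}&=-(544y^4+24544y^3+362432y^2+5478656y+5013504),\\
\frac{\Pi\,S(30)}{n-14}&=-(364y^3+14336y^2+232752y+1252800).
\end{align*}
All three quantities are negative. The function $P$ is quadratic in $\tau$ with positive leading coefficient, so it has a zero $\tau>30$. The functions $P_2$ and $S$ are affine in $\tau$, with slopes
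\[
24(n+4)M_1\Big(2\,\frac{n+6}{n-10}-5\Big)<0\qquad\text{and}\qquad12\,\frac{n+6}{n-8}-40<0.
\]
So $P_2$ and $S$ are still negative at that zero. This proves \eqref{eq:goal}, and with it Proposition \ref{prop:F}. \qed

\section{Estimates for a single bubble}\label{app:one}

The expansions below parallel those of \cite{B08}. We keep the notation of the proof of Proposition \ref{prop:add}.

\begin{lemm}\label{lemm:one}
As $\lambda\to0$, uniformly for $a\in K$,
\[
J(U_j)=J_0+\sigma^2F_0(a)+o(\sigma^2),\qquad J'(U_j)=2\sigma\chi_jS_jq_a+o(\sigma)\quad\text{in }H^{-1}.
\]
\end{lemm}

\begin{proof}
Let $h=h_j$, $U=T_jU_a$ and $d=\lambda+|x-x_j|$. For $i\leq2$ we have
\[
|\partial^ih|\leq Cd^{6-i},\qquad|\partial^iU|\leq C\lambda^{\frac{n-2}2}d^{2-n-i}.
\]
On the support of $U_j$ the metric is $g=\exp(h)$, with $h$ trace-free and divergence-free. Hence (see \cite{B08} for the second formula)
\[
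g^{ik}=\delta_{ik}-h_{ik}+\tfrac12h_{il}h_{lk}+O(d^{18}),\qquad R_g=-\tfrac14|\partial h|^2+O(d^{16}).
\]

We begin with the energy. The cutoffs, and the tails of the integrals over $\RR^n$ below, contribute $O(\lambda^{n-2})$. The remainder terms contribute at most $C\lambda^{n-2}\int d^{20-2n}=O(\lambda^{18})$. Both are $o(\sigma^2)$. The tensor $\partial_iU\partial_kU-c_n\partial_i\partial_k(U^2)$ is a multiple of $\delta_{ik}$, so the term linear in $h$ is
\[
-\int h_{ik}\partial_iU\partial_kU=-c_n\int U^2\,\partial_i\partial_kh_{ik}=0.
\]
After rescaling, the terms quadratic in $h$ give $\sigma^2F_0(a)$. This proves the first formula.

For the second, we use $-\Delta U=\kappa U^p$ and $\Delta_g=\partial_i(g^{ik}\partial_k)$. On $B_{\rho_j}(x_j)$ they give
\[
L_gU_j-\kappa U_j^p=h_{ik}\partial_i\partial_kU+O\big(\lambda^{\frac{n-2}2}d^{12-n}\big)=\sigma S_jq_a+O\big(\lambda^{\frac{n-2}2}d^{12-n}\big).
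\]
Since $12<\frac{n-2}2$, the error has $L^{N'}$ norm $O(\lambda^{12})$. On the rest of the support of $U_j$, both $L_gU_j-\kappa U_j^p$ and $\sigma\chi_jS_jq_a$ are $O(\lambda^{(n-2)/2})$. As $L^{N'}$ embeds in $H^{-1}$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} A. Ambrosetti and A. Malchiodi, \emph{A multiplicity result for the Yamabe problem on $S^n$}, J. Funct. Anal. \textbf{168} (1999), 529--561.

\bibitem{BeM} M. Berti and A. Malchiodi, \emph{Non-compactness and multiplicity results for the Yamabe problem on $S^n$}, J. Funct. Anal. \textbf{180} (2001), 210--241.

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. \textbf{100} (1991), 18--24.

\bibitem{B05} S. Brendle, \emph{Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. \textbf{69} (2005), 217--278.

\bibitem{B07} S. Brendle, \emph{Convergence of the Yamabe flow in dimension 6 and higher}, Invent. Math. \textbf{170} (2007), 541--576.

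\bibitem{B08} S. Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc. \textbf{21} (2008), 951--979.

\bibitem{BM} S. Brendle and F. C. Marques, \emph{Blow-up phenomena for the Yamabe equation II}, J. Differential Geom. \textbf{81} (2009), 225--250.

\bibitem{CCR} A. Carlotto, O. Chodosh and Y. A. Rubinstein, \emph{Slowly converging Yamabe flows}, Geom. Topol. \textbf{19} (2015), 1523--1568.

\bibitem{DHR} O. Druet, E. Hebey and F. Robert, \emph{Blow-up theory for elliptic PDEs in Riemannian geometry}, Mathematical Notes 45, Princeton University Press, 2004.

\bibitem{GL} L. Gong and Y. Y. Li, \emph{Conformal metrics of constant scalar curvature with unbounded volumes}, Proc. Lond. Math. Soc. (2025).

\bibitem{KMS} M. A. Khuri, F. C. Marques and R. M. Schoen, \emph{A compactness theorem for the Yamabe problem}, J. Differential Geom. \textbf{81} (2009), 143--196.

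\bibitem{Obata} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. \textbf{6} (1971), 247--258.

\bibitem{Schoen} R. M. Schoen, \emph{On the number of constant scalar curvature metrics in a conformal class}, Differential geometry, Pitman Monogr. Surveys Pure Appl. Math. 52, Longman, 1991, 311--320.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surv. Differ. Geom. \textbf{24}, International Press, 2022, 441--480.

\bibitem{Simon} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983), 525--571.

\bibitem{Struwe} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. \textbf{187} (1984), 511--517.

\bibitem{Thurston} W. P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979, Chapters 5--6.

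\bibitem{Tru} N. S. Trudinger, \emph{Remarks concerning the conformal deformation of Riemannian structures on compact manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{22} (1968), 265--274.

\end{thebibliography}

\end{document}
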